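# Convergence of linear surface finite elements for mean curvature flow coupled to reaction-diffusion systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that piecewise linear surface finite elements converge for closed surfaces in $\mathbb R^3$ that move by mean curvature, forced by a reaction-diffusion system on the surface. The scheme is Dziuk's algorithm, with consistent or lumped mass, combined with an IMEX Euler method and a time step $\tau=O(h^2)$. To our knowledge, earlier convergence proofs for Dziuk's algorithm on general closed surfaces require polynomial degree at least three. While the mesh remains regular, the maximum-norm errors are $O(h^2|\log h|)$ for the surface and the concentrations, and $O(h)$ for the normals and the gradients. We prove that the mesh does remain regular for a time independent of $h$. A bounded number of remeshings then gives convergence on any interval on which the solution is smooth. An explicit example shows that, without remeshing, the mesh can collapse while the exact surface is smooth.

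## 1 Introduction

In many applications of surface reaction-diffusion systems (RDSs), such as tumour growth and cell motility [3, 13], the reacting substances move the surface that carries them. The basic model for a closed surface $\Gamma(t)\subset\mathbb R^3$ and concentrations $u=(u_1,\dots,u_r)$ is

$$
V=-H+g(u),\qquad \partial^\circ u+VHu-D\Delta_\Gamma u=f(u)\qquad\text{on }\Gamma(t),\quad 0<t\le T. \tag{1.1}
$$

Here $V$ is the normal velocity, $H$ is the sum of the principal curvatures, $\partial^\circ$ is the normal time derivative, and $D=\operatorname{diag}(D_1,\dots,D_r)$ is positive. For $g=0$ the surface moves by mean curvature flow.

Frittelli, Madzvamuse, Sgura and Venkataraman [15] analysed the lumped surface finite element method with implicit-explicit (IMEX) Euler time stepping on a stationary surface. They proved that it preserves invariant rectangles and converges at the optimal rate, and they named evolving surfaces as the next problem. Their paper [16] treats invariant regions when the motion is prescribed. This theory is tied to piecewise linear elements, which are also the usual choice in simulations. When the surface is an unknown, however, convergence of linear elements is not known even for $g=0$. That case is the algorithm published by Dziuk in 1991 [8].

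Linear elements are known to converge for curves [9, 4], for graphs [6], and on surfaces with prescribed motion [10, 21]. For closed surfaces that are themselves unknown, the results we know of use higher degree.

- Degree at least two suffices for a regularized velocity law [20], and for different schemes that also evolve the normal and the curvature [18, 19, 12].
- For Dziuk's algorithm, Li [22] proved convergence of the semi-discretization for degree at least six.
- Bai and Li [2] proved convergence of the fully discrete algorithm for degree at least three.

Linear elements present a specific difficulty. The discrete curvature of an inscribed polyhedron converges weakly, but not pointwise [17]. If the discrete normals have an error $\kappa h$, the vertices acquire a tangential velocity of order $\kappa^2h$, which is comparable to the mesh size. The mesh can therefore distort at a rate $\kappa^2$. To control it for a fixed time one must show that $\kappa$ is bounded, and the loss of even a logarithm is too much.

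This paper makes three contributions.

1. We prove maximum-norm error estimates for the fully discrete scheme, with no logarithm in the error of the normals, for as long as the mesh is regular (Theorem 1). No Delaunay condition is needed.
2. We prove that the mesh stays regular for a time independent of $h$ (Theorem 2), and that a bounded number of remeshings gives convergence on all of $[0,T]$ (Theorem 3).
3. We show that the time restriction in Theorem 2 cannot be removed in general (Proposition 1).

We measure the error by the distance to the exact surface, an idea due to Bai and Li [2]. Our gradient bound is a nonlinear parabolic counterpart of the estimate of Rannacher and Scott [23], but it is proved differently. We use the continuous heat kernel above the mesh scale, and a compactness argument in the spirit of Avellaneda and Lin [1] at the mesh scale.

Section 2 introduces the scheme, and Section 3 studies a single time step. Section 4 contains the error analysis and the three theorems. Section 5 gives the example.

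## 2 The problem and its discretization

### 2.1 The continuous problem

Let $f$ and $g$ be smooth. Let $(\Gamma,u)$ be a smooth solution of (1.1) on $[0,T]$, with $\Gamma(t)$ closed and embedded. The signed distance $d(x,t)$ is smooth in a tube of fixed width around $\Gamma(t)$. We write

$$
\nu=\nabla d,\qquad \mathbf a=x-d\nu,\qquad \Pi=I-\nu\otimes\nu,\qquad B=\nabla_\Gamma\nu,\qquad H=\operatorname{tr}B .
$$

Functions on $\Gamma(t)$ are extended to be constant along normals. Thus $\partial_td=-V$. The normal flow identifies all the surfaces $\Gamma(t)$ with $\Gamma(0)$. Under this identification $\partial^\circ$ is the partial time derivative, and the area element grows at the rate $VH$.

### 2.2 Space discretization

A *mesh* $S$ is a closed oriented triangulated surface with vertices $x_i$ and piecewise constant unit normal $\nu_h$.

- It is *$\sigma$-regular* if every triangle has diameter at most $\sigma h$ and inradius at least $h/\sigma$.
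- It *lies over* $\Gamma(t)$ if it is contained in the tube, $\nu_h\cdot\nu>0$, and $\mathbf a(\cdot,t):S\to\Gamma(t)$ is a homeomorphism. We then identify functions on $S$ with their lifts to $\Gamma(t)$.

Let $\chi_i$ be the piecewise linear nodal basis and $I_h$ the interpolation operator. The function with nodal vector $\xi$ is denoted by $\xi_h$. The stiffness and mass matrices are

$$
A_{ij}=\int_S\nabla\chi_i\cdot\nabla\chi_j,\qquad M_{ij}=\int_SI_h(\chi_i\chi_j)\quad\text{or}\quad M_{ij}=\int_S\chi_i\chi_j .
$$

All our theorems hold for both choices of $M$.

### 2.3 Time discretization

Let $t_n=n\tau$, $\Gamma_n=\Gamma(t_n)$ and $\delta\xi^n=(\xi^{n+1}-\xi^n)/\tau$. Throughout, $0<\tau\le\Lambda h^2$ with $\Lambda$ fixed but arbitrary. Given the mesh $S^n$ with vertices $x^n$, and nodal concentrations $U^n$, the scheme is

$$
M^n\delta x^n+A^nx^{n+1}=G^n,\qquad G_i^n=g(U_i^n)\int_{S^n}\chi_i\nu_h, \tag{2.1}
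$$

$$
\delta(M^nU^n)+DA^{n+1}U^{n+1}=M^nf(U^n). \tag{2.2}
$$

For $g=0$, (2.1) is Dziuk's algorithm. On a fixed mesh with lumped mass, (2.2) is the scheme of [15].

If $S^n$ lies over $\Gamma_n$, the errors are the functions on $\Gamma_n$ given by

$$
z^n=d(\cdot,t_n)|_{S^n},\qquad w^n=U_h^n-u(t_n).
$$

Thus $S^n$ is the normal graph of $z^n$. The nodal vectors of $z^n$ and $w^n$ are denoted by $\varepsilon^n$ and $e^n$. The initial error is measured by

$$
E=1+h^{-2}\max_i\big(|\varepsilon_i^0|+|e_i^0|\big).
$$

For interpolated initial data, $E=1$.

## 3 Estimates for one time step

Constants in $\lesssim$ and $O(\cdot)$ depend only on $\sigma$, $\Lambda$, the data $f,g,D$ and the exact solution. We always take $h$ sufficiently small. Put

$$
\kappa_n=1+\frac{\|\nabla\varepsilon_h^n\|_\infty}{h},\quad \lambda_n=1+\frac{\|\nabla e_h^n\|_\infty}{h},\quad N_n=\kappa_n+\lambda_n,\quad Z_n=\|z^n\|_\infty+\|w^n\|_\infty .
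$$

Until the last step of the proof of Theorem 1 we assume:

**(H)** For $0\le n\le\bar n$, the mesh $S^n$ is $\sigma$-regular and lies over $\Gamma_n$, and $Z_n\le h^{2-\eta}$.

The inverse inequality then gives $N_n\lesssim h^{-\eta}$. Finitely many powers of $N_n$ occur below, and $p$ denotes an absolute constant that dominates their exponents. Lower-order terms are measured by

$$
b_n=N_n^p(h^2+Z_n).
$$

We fix $\eta>0$ so small that $b_n\le h^{7/4}$. The index $n$ is omitted where possible, and $\nu_i,\Pi_i,V_i$ denote values at $(x_i^n,t_n)$.

On a triangle, the gradient of $d$ is the projection of $\nu$ onto that triangle. It differs from $\nabla\varepsilon_h$ by $O(h)$. Hence

$$
|\nu_h-\nu|+|\nabla z|\lesssim\kappa h,\qquad |\nabla w|\lesssim\lambda h. \tag{3.1}
$$

The area element of $S$ over $\Gamma$ is

$$
F=\det(I+zB)\sqrt{1+|(I+zB)^{-1}\nabla z|^2}=1+Hz+O(z^2+|\nabla z|^2). \tag{3.2}
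$$

Similarly, the Dirichlet forms of $S$ and $\Gamma$ differ by a relative error $O(|z|+|\nabla z|^2)$.

Let $v=\delta x^n$. During a time step we interpolate $x$ and $U$ linearly in time. A *material point* is a point of the mesh with fixed barycentric coordinates.

**Lemma 1 (Motion of the mesh).** *We have*

$$
|v_i|\lesssim\kappa,\qquad |\Pi_iv_i|\lesssim\kappa^2h,\qquad \nu_i\cdot v_i=\delta\varepsilon_i+V_i+O(\kappa^2h^2). \tag{3.3}
$$

*During the step, the edge lengths and triangle areas change at a relative rate $O(\kappa^2)$, and the entries of $h^{-2}M$ and $A$ change at a rate $O(\kappa^2)$. The mesh continues to lie over $\Gamma(t)$, and $\kappa_{n+1}\lesssim\kappa_n$. The projection of a material point moves, relative to the normal flow, with velocity $\Pi v_h+O(b)=O(\kappa^2h)$.*

*Proof.* Equation (2.1) reads $(M+\tau A)v=Y$ with $Y=G-Ax$. For a triangle $K$ containing $x_i$, let $\mathbf e_K$ be the opposite edge, oriented so that $|K|\nabla\chi_i=\frac12\nu_h\times\mathbf e_K$. These edges form a closed polygon, so

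$$
(Ax)_i=\sum_K|K|\nabla\chi_i=\frac12\sum_K(\nu_h|_K-\nu_i)\times\mathbf e_K .
$$

Relative to $\nu_i$, the first factor has tangential part $O(\kappa h)$ and normal part $O(\kappa^2h^2)$. The second has tangential part $O(h)$ and normal part $O(\kappa h^2)$. Therefore

$$
|(Ax)_i|\lesssim\kappa h^2,\qquad|\Pi_i(Ax)_i|\lesssim\kappa^2h^3. \tag{3.4}
$$

The vector $G_i$ satisfies the same bounds.

The symmetric matrix $h^{-2}(M+\tau A)$ couples only neighbouring vertices, and its spectrum lies in a fixed compact subset of $(0,\infty)$. Approximating $1/s$ by polynomials on that set, as in [7], gives

$$
|(M+\tau A)^{-1}_{ij}|\lesssim h^{-2}\exp(-c|x_i-x_j|/h). \tag{3.5}
$$

Since $|\Pi_iY_j|\lesssim\kappa^2h^3+\kappa h^2|x_i-x_j|$, summation over $j$ proves the first two bounds in (3.3). The third is Taylor's formula for $d$.

For an edge $ij$, (3.1) and (3.3) give $(x_i-x_j)\cdot(v_i-v_j)=O(\kappa^2h^2)$. During the step this quantity changes by at most $\tau|v_i-v_j|^2\lesssim\kappa^2h^2$. This proves the rate for the lengths. The areas and the matrix entries are smooth functions of the lengths.

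The nodal distances change by $O(\kappa h^2)$, so the bound for $\nu_h-\nu$ in (3.1) persists. The projection $\mathbf a$ therefore preserves orientation on every triangle. It has degree one, so it remains a homeomorphism. The last assertion follows from $\partial_t\mathbf a=V\nu+O(|d|)$ and $\nabla\mathbf a=\Pi+O(|d|)$. ∎

**Lemma 2 (Pointwise error equations).** *At every vertex,*

$$
M^n\delta\varepsilon+A^n\varepsilon^{n+1}=O(h^2),\qquad M^n\delta e+DA^ne^{n+1}=O(\kappa^2h^2). \tag{3.6}
$$

*Moreover, with the right-hand sides lifted from $S^n$,*

$$
\delta z=\nu\cdot v_h-V+O(b),\qquad \delta w=(\delta U)_h-\partial^\circ u-\nabla_\Gamma u\cdot v_h+O(b). \tag{3.7}
$$

*Finally, $|\delta\varepsilon|+|\delta z|\lesssim\kappa$ and $|\delta e|+|\delta w|\lesssim\lambda+\kappa^2$.*

*Proof.* For neighbours $i,j$, (3.3) gives $\nu_i\cdot v_j=\delta\varepsilon_j+O(1)$. Also $\nu_i\cdot(x_j-x_i)=\varepsilon_j-\varepsilon_i+O(h^2)$. The rows of $A$ sum to zero, so $\nu_i\cdot(Ax)_i=(A\varepsilon)_i+O(h^2)$. Multiplying row $i$ of (2.1) by $\nu_i$ gives the first equation in (3.6). Its constant does not depend on $\kappa$.

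Let $\mathbf u^n$ be the nodal vector of $u(t_n)$. By Lemma 1, $\delta\mathbf u_i=(\partial^\circ u)_i+O(\kappa^2h)$ and $\delta M=O(\kappa^2h^2)$. Taylor's formula and (3.4) give $A^{n+1}\mathbf u^{n+1}=O(\kappa h^2)$. Hence (2.2) implies

$$
(M^{n+1}+\tau DA^{n+1})\delta e=-DA^{n+1}e^n+O(\kappa^2h^2).
$$

Now (3.5) gives $|\delta e|\lesssim\lambda+\kappa^2$. Replacing the matrices by those of level $n$ gives the second equation in (3.6).

Let $y(t)$ be the projection of a material point. Differentiation along it yields

$$
\partial^\circ z=\nu\cdot v_h-V-\nabla z\cdot\dot y,\qquad \partial^\circ w=(\delta U)_h-\partial^\circ u-\nabla(u+w)\cdot\dot y .
$$

Insert $\dot y=\Pi v_h+O(b)$ and use (3.1). During the step, the material point above a fixed $y$ moves by $O(\kappa^2h^3)$ within the mesh. The functions $v_h$ and $(\delta U)_h$ have gradients $O(N^2/h)$, so this changes them by $O(b)$. Averaging over the step proves (3.7), and the remaining bounds follow. ∎

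## 4 Stability and error analysis

### 4.1 Weak consistency

The residuals in (3.6) are of order one per unit mass. We show that they are of second order when tested against smooth functions. For a smooth function $\varphi$ on $\Gamma(0)$ and $k=0,1,2$, define

$$
\|\varphi\|_k=\sum_{j=0}^5h^{\max(j-k,0)}\|\nabla^j\varphi\|_{L^1}.
$$

Then $h\|\varphi\|_{k+1}\le\|\varphi\|_k$. The Sobolev embedding on balls of radius $h$ gives

$$
\sum_Kh^2\sup|\nabla^j\varphi|\lesssim\|\varphi\|_k\qquad(j\le k),
$$

where each supremum is taken over an $O(h)$ neighbourhood of the projected triangle $K$. We use this to sum local Taylor estimates.

Set $a_n=\kappa_nh^2$ and $a_n'=(\lambda_n+\kappa_n^p)h^2$. For two sequences of linear functionals of $\varphi$, we write $X\equiv Y$ if $X^n-Y^n=\delta P^n+R^n$ with

$$
|P^n(\varphi)|\lesssim a_n\|\varphi\|_0,\qquad |R^n(\varphi)|\lesssim a_n\|\varphi\|_2+b_n\|\varphi\|_1. \tag{4.1}
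$$

We write $X\equiv'Y$ if the same holds with $a_n'$ in place of $a_n$. It will be essential that $a_n$ is linear in $\kappa_n$ and that $a_n'$ is linear in $\lambda_n$.

**Lemma 3 (Weak error equations).** *Let $q=w+Huz$. Then*

$$
\delta\int_\Gamma z\varphi\equiv\int_\Gamma z\,\Delta_\Gamma\varphi,\qquad \delta\int_\Gamma q\varphi\equiv'\int_\Gamma\big(Dq+(V-DH)u\,z\big)\Delta_\Gamma\varphi. \tag{4.2}
$$

*Proof.* We treat one component of $u$ at a time, so $u$ and $D$ may be regarded as scalars. We use two vector fields in the tube:

$$
\psi^\perp=\varphi\nu,\qquad \psi^\parallel=(I+dB)X,\quad\text{where }X=u\nabla_\Gamma\varphi .
$$

*Step 1: lumping and implicit terms.* For nodal vectors $\xi,\xi'$,

$$
\xi'\cdot(M+\tau A)\xi=\int_S\xi_h'\xi_h+\ell(\xi',\xi),\qquad \ell(\xi',\xi)=\sum_{\text{edges }ij}c_{ij}(\xi'_i-\xi'_j)(\xi_i-\xi_j).
$$

Here $|c_{ij}|\lesssim h^2$ and $|\delta c_{ij}|\lesssim\kappa^2h^2$. The same holds with $\tau D$ in place of $\tau$.

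By (3.3), $v_i-v_j=\delta(\varepsilon_i-\varepsilon_j)\nu_i+O(\kappa^2h)$. Hence, for either field $\psi$,

$$
\ell(\psi,v)=\sum\omega_{ij}\,\delta(\varepsilon_i-\varepsilon_j)+O\Big(\kappa^2h^3\sum|\psi_i-\psi_j|\Big),\qquad \omega_{ij}=c_{ij}\,\nu_i\cdot(\psi_i-\psi_j).
$$

The remainder is $O(b\|\varphi\|_1)$ for $\psi^\perp$ and $O(\kappa^2h^2\|\varphi\|_2)$ for $\psi^\parallel$.

In both cases $\sum|\omega_{ij}|\lesssim\|\varphi\|_0$. For $\psi^\parallel$ this uses $\nu_i\cdot\psi_i=0$ and $\nu_i\cdot\psi_j=O(h|\psi_j|)$. Lemma 1 gives $\sum|\delta\omega_{ij}|\lesssim\kappa^2\|\varphi\|_1$. Since $|\varepsilon_i-\varepsilon_j|\lesssim\kappa h^2$, the discrete product rule with $P=\sum\omega_{ij}(\varepsilon_i-\varepsilon_j)$ shows that

$$
\ell(\psi^\perp,v)\equiv0,\qquad \ell(\psi^\parallel,v)\equiv'0 .
$$

Likewise $\delta U_i-\delta U_j=\delta(e_i-e_j)+O(\kappa^2h)$. The same argument with $P=\ell(\varphi,e)$ gives $\ell(\varphi,\delta U)\equiv'0$.

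Testing (2.1) with the nodal values of $\psi$ gives

$$
\int_SI_h\psi\cdot v_h+\ell(\psi,v)+\int_S\operatorname{div}_SI_h\psi=\int_SI_h\big(g(U)\psi\big)\cdot\nu_h. \tag{4.3}
$$

By the divergence theorem on each triangle,

$$
\int_S\operatorname{div}_S(I_h\psi-\psi)=\sum_{\text{edges}}\int(I_h\psi-\psi)\cdot\mu. \tag{4.4}
$$

Here $\mu$ is the sum of the two outer conormals of the edge. It is parallel to the sum of the two adjacent normals, so $|\mu|\lesssim\kappa h$ and $|\Pi\mu|\lesssim\kappa^2h^2$.

*Step 2: the normal field.* Take $\psi=\psi^\perp$. By (4.4), removing the interpolation operators from (4.3) and replacing $U$ by $u$ costs $O(\kappa h^2\|\varphi\|_2+b\|\varphi\|_0)$.

The integral $\int_S\operatorname{div}_S\psi$ is the first variation of area under $z\mapsto z+s\varphi$. By (3.2) it equals

$$
\int_\Gamma(H\varphi+\nabla z\cdot\nabla\varphi)+O(b\|\varphi\|_1).
$$

Together with (3.7), this gives

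$$
\int_\Gamma\big(\delta z+V+H-g(u)\big)\varphi+\int_\Gamma\nabla z\cdot\nabla\varphi\equiv0 .
$$

Now $V+H-g(u)=0$, and moving $\delta$ outside the integral costs $O(b\|\varphi\|_0)$. This proves the first relation in (4.2).

*Step 3: the tangential field.* Take $\psi=\psi^\parallel$, so that $\psi\cdot\nu=0$. On a triangle,

$$
\nu\cdot I_h\psi=\sum_j\chi_j(\psi_j-\psi)\cdot(\nu-\nu_j)+\psi\cdot(\nu-I_h\nu).
$$

Thus the normal part of $I_h\psi-\psi$ is $O(h^2\sup(|\psi|+|\nabla\psi|))$, and its tangential part is $O(h\sup|\nabla\psi|)$. The same holds for $g(u)\psi$. These errors are paired with $v_h$, $\mu$ and $\nu_h$, whose tangential parts are $O(\kappa^2h)$, $O(\kappa^2h^2)$ and $O(\kappa h)$. Removing the interpolation operators from (4.3) therefore costs $O(\kappa^2h^2\|\varphi\|_2+b\|\varphi\|_1)$.

The flow of $\psi$ moves the base point of the graph along $X$ and keeps the height fixed. Change variables in $\int_\Gamma F$ and differentiate. Using (3.2) and $\int_\Gamma\operatorname{div}_\Gamma X=0$, we get

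$$
\int_S\operatorname{div}_S\psi=\int_\Gamma z\operatorname{div}_\Gamma(HX)+O(\kappa^2h^2\|\varphi\|_2).
$$

Also $\int_Sg(u)\psi\cdot\nu_h=-\int_\Gamma g(u)X\cdot\nabla z+O(b\|\varphi\|_1)$. Consequently

$$
\int_Su\nabla_\Gamma\varphi\cdot v_h\equiv'-\int_\Gamma VX\cdot\nabla z\equiv'\int_\Gamma Vuz\,\Delta_\Gamma\varphi. \tag{4.5}
$$

*Step 4: the concentrations.* Write $\delta(MU)=M^{n+1}\delta U+(\delta M)U^n$, and test (2.2) with the nodal values of $\varphi$ on $S^n$. Replacing $M^{n+1},A^{n+1}$ by $M^n,A^n$ costs $O(b\|\varphi\|_1)$. So does replacing $U^n$ by $\mathbf u^n$ in the terms containing $\delta M$ and $f$. By Step 1 and the accuracy of the quadrature,

$$
\int_S(\delta U)_hI_h\varphi+D\int_S\nabla U_h\cdot\nabla I_h\varphi+\varphi\cdot(\delta M)\mathbf u\equiv'\int_\Gamma f(u)\varphi. \tag{4.6}
$$

By (3.7), the first term is

$$
\equiv'\delta\int_\Gamma w\varphi+\int_\Gamma\varphi\,\partial^\circ u+\int_S\varphi\nabla_\Gamma u\cdot v_h .
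$$

Put $\omega=I_h\varphi-\varphi$. Up to $O(b\|\varphi\|_1)$, the second integral in (4.6) equals

$$
\int_\Gamma\nabla(u+w)\cdot\nabla(\varphi+\omega)=\int_\Gamma\big(-\varphi\Delta_\Gamma u-w\Delta_\Gamma\varphi-\omega\Delta_\Gamma u+\nabla w\cdot\nabla\omega\big).
$$

The last two terms are $O(\lambda h^2\|\varphi\|_2)$.

For the third term in (4.6), hold the function $\zeta=u(t_n)\varphi$ on $\Gamma(0)$ fixed, and let $\zeta_K$ be its mean over the triangle $K$. Then

$$
\varphi\cdot(\delta M)\mathbf u=\sum_K(\delta|K|)\zeta_K+O(\kappa^2h^2\|\varphi\|_2).
$$

At both time levels, $\sum|K|\zeta_K=\int_\Gamma\zeta F$. The last assertion of Lemma 1 gives $\sum|K|^{n+1}\delta\zeta_K\equiv'\int_S\nabla_\Gamma\zeta\cdot v_h$. The discrete product rule now yields

$$
\varphi\cdot(\delta M)\mathbf u\equiv'\int_\Gamma VHu\varphi+\delta\int_\Gamma Huz\,\varphi-\int_S\nabla_\Gamma(u\varphi)\cdot v_h .
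$$

Here the remainder $F-1-Hz=O(\kappa^2h^2)$ has been included in $P$.

Insert these three expressions in (4.6) and use (1.1). This leaves

$$
\delta\int_\Gamma q\varphi\equiv'\int_\Gamma Dw\,\Delta_\Gamma\varphi+\int_Su\nabla_\Gamma\varphi\cdot v_h .
$$

Formula (4.5) completes the proof. ∎

### 4.2 Estimates above the mesh scale

Let $\kappa_n^*$ and $\lambda_n^*$ be the maxima of $\kappa_m$ and $\lambda_m$ over $t_n-h\le t_m\le t_n$. Put $E_n=E$ if $t_n<h$, and $E_n=0$ otherwise.

**Lemma 4 (Size and oscillation of the error).** *We have*

$$
Z_n\lesssim Eh^2+|\log h|\max_{m\le n}a_m'+\tau\sum_{m<n}\frac{b_m}{\sqrt{t_n-t_m}}. \tag{4.7}
$$

*Let $R$ be fixed, $m\le n$, and $\varrho=\operatorname{dist}(y,y')+\sqrt{t_n-t_m}\le Rh$. For $h$ small depending on $R$, and with constants independent of $R$,*

$$
\begin{aligned}
|z^n(y)-z^m(y')|&\lesssim h^2(\kappa_n^*+E_n)\log(2+\varrho/h),\\
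|w^n(y)-w^m(y')|&\lesssim h^2\big(\lambda_n^*+(\kappa_n^*)^p+E_n\big)\log(2+\varrho/h).
\end{aligned} \tag{4.8}
$$

*Proof.* Put $W=(z,q)$ and

$$
\mathcal D=\begin{pmatrix}1&0\\(V-DH)u&D\end{pmatrix}.
$$

The system $\partial^\circ W=\Delta_\Gamma(\mathcal DW)$ is parabolic in the sense of Petrovskii and has smooth coefficients. We extend the coefficients and the metric slightly beyond $T$.

We use the classical bounds for its fundamental matrix $\Phi(y,t;y',s)$. Every derivative of total order $k$, with time derivatives counted twice, is bounded by

$$
C_k(t-s)^{-1-k/2}\exp\big(-c\operatorname{dist}(y,y')^2/(t-s)\big). \tag{4.9}
$$

See [11] or [14, Chapter 9]. The parametrix construction given there transfers to closed manifolds by a partition of unity.

Let $\varphi(s)$ be a row of $\Phi(y,t_n+h^2;\cdot,s)$. It satisfies $\partial^\circ\varphi+\mathcal D^T\Delta_\Gamma\varphi+VH\varphi=0$. For $s\le t_n$, (4.9) gives

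$$
\|\varphi(s)\|_k\lesssim(t_n-s+h^2)^{-k/2},\qquad\|\partial^\circ\varphi(s)\|_0\lesssim(t_n-s+h^2)^{-1}. \tag{4.10}
$$

Let $\mathcal W_s$ be the piecewise linear interpolant in time of the functionals $\int_{\Gamma_m}W^m\cdot(\,\cdot\,)-P^m$, with $P^m$ from Lemma 3. For $s\in[t_m,t_{m+1}]$, Lemma 2 and (4.1) show that $\mathcal W_s$ differs from $\int_{\Gamma_m}W^m\cdot(\,\cdot\,)$ by $O(a_m'\|\cdot\|_0)$. Freezing the coefficients at $t_m$ costs $O(\tau Z_m\|\varphi\|_2)$. Hence Lemma 3 gives

$$
\Big|\frac{d}{ds}\mathcal W_s(\varphi(s))\Big|\lesssim a_m'\big(\|\varphi\|_2+\|\partial^\circ\varphi\|_0\big)+b_m\|\varphi\|_1. \tag{4.11}
$$

The integral of $\Phi(y,t_n+h^2;\cdot,t_n)$ is $I+O(h^2)$. By (3.1) and (4.9), $\mathcal W_{t_n}(\varphi(t_n))$ therefore equals the corresponding component of $W^n(y)$ up to $O(a_n')$.

Since $\mathcal D$ is triangular, the first row of $\Phi$ has only its first entry nonzero. For that row, all these estimates hold with $a$ in place of $a'$.

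Integrating (4.11) from $0$ to $t_n$ and using (4.10) proves (4.7).

For (4.8), integrate from a grid time $s_0$. Choose $s_0\in[t_n-h,t_n-h/2]$ if $t_n\ge h$, and $s_0=0$ otherwise. Subtract the resulting formulas for $(y,t_n)$ and $(y',t_m)$. We may assume $\varrho\ge h$. Let $\bar a$ be the maximum over $[s_0,t_n]$ of $a$ for the first row, and of $a'$ for the other rows.

- The times $s>t_n-2\varrho^2$ contribute $O(\bar a\log(2+\varrho/h)+\varrho h^{7/4})$, by (4.10).
- At earlier times, the difference of the two kernels satisfies (4.10) with an extra factor $\varrho/\sqrt{t_n-s}$, by (4.9). These times contribute $O(\bar a+\varrho h^{7/4}|\log h|)$.
- The data at $s_0$ contribute $O(\bar a+\varrho h^{-1/2}h^{2-\eta})$ if $t_n\ge h$, and $O(\bar a+Eh^2)$ otherwise.

The terms with an explicit factor $\varrho$ are $o(h^2)$. This proves (4.8) for $z$ and $q$, and hence for $w=q-Huz$. ∎

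### 4.3 An estimate at the mesh scale

Lemma 4 alone gives only $\kappa\lesssim\kappa^*+E_n$. The next lemma supplies the small factor needed to absorb $\kappa^*$. It is stated in units where $h=1$.

**Lemma 5 (Smoothing on a planar mesh).** *Fix $\sigma,\Lambda,D,\theta>0$. There is $R$ with the following property. Consider a planar $\sigma$-regular triangulation that covers the disc of radius $R+\sigma$ and has a vertex $x_0=0$. Let $\tau\le\Lambda$. Suppose that, for $|x_i|\le R$ and $-R\le t_m\le t_{m+1}\le0$,*

$$
|(M\delta\xi^m+DA\xi^{m+1})_i|\le1/R,\qquad|\delta\xi_i^m|\le1,\qquad|\xi_i^{m+1}|\le\log(2+|x_i|+|t_{m+1}|).
$$

*Then $|\xi_j^0-\xi_0^0|\le\theta$ for every neighbour $x_j$ of $x_0$.*

*Proof.* Suppose not, and take counterexamples with $R\to\infty$. Along a subsequence, the meshes converge to a $\sigma$-regular triangulation of the plane, and $\tau\to\hat\tau\in[0,\Lambda]$. The nodal values converge to a function $\xi$, defined for $t\le0$, that grows at most logarithmically and is not constant in space at $t=0$.

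Put $L=DM^{-1}A$. The limit solves $\dot\xi=-L\xi$ if $\hat\tau=0$, and the implicit Euler version of this equation if $\hat\tau>0$. Thus

$$
\xi(0)=F_t(L)\xi(-t),\qquad F_t(\zeta)=e^{-t\zeta}\quad\text{or}\quad(1+\hat\tau\zeta)^{-t/\hat\tau}.
$$

To interpret and estimate this formula we use exponential weights, as in [5]. On $\ell^2$ with the inner product given by $M$, the operator $L$ is bounded and self-adjoint, with spectrum in some interval $[0,\beta]$. Conjugation by the weight $e^{-\alpha|x_i|}$ changes $M$ and $A$, and hence $L$, by $O(\alpha)$ in operator norm. So $L$ acts on the weighted spaces for small $\alpha$, and these spaces contain $\xi(t)$.

Take $t$ large and $\alpha=c/t$ with $c$ small. On the boundary of the triangle

$$
\{\zeta:\ |\operatorname{Im}\zeta|\le\operatorname{Re}\zeta+1/t,\ \ \operatorname{Re}\zeta\le\beta+1\},
$$

the conjugated resolvent is bounded by $C/(|\zeta|+1/t)$, and $|F_t(\zeta)|\le Ce^{-c't|\zeta|}$. By Cauchy's formula, $L^2F_t(L)$ has weighted norm $O(t^{-2})$. The weighted norm of $\xi(-t)$ is $O(t\log t)$. Letting $t\to\infty$ gives $L^2\xi(0)=0$.

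The same argument applies at every time, so $\xi$ is affine in $t$. Its logarithmic growth forces it to be independent of $t$. Hence $A\xi=0$.

Let $\mathcal E(\rho)=\int_{|x|<\rho}|\nabla\xi_h|^2$. For large $\rho$, choose a cut-off $\chi$ that equals one for $|x|\le2\rho$, vanishes for $|x|\ge3\rho$, and has gradient $O(1/\rho)$. Testing $A\xi=0$ with the nodal vector $\chi^2\xi$ gives

$$
\mathcal E(\rho)\le(\chi\xi)\cdot A(\chi\xi)=-\frac12\sum_{i,j}A_{ij}\big(\chi(x_i)-\chi(x_j)\big)^2\xi_i\xi_j\le C\log^2\rho .
$$

Next test with $\chi(\xi-\bar\xi)$, where $\bar\xi$ is the mean of $\xi_h$ over $\rho<|x|<4\rho$. Poincaré's inequality on this annulus gives $\mathcal E(\rho)\le C(\mathcal E(4\rho)-\mathcal E(\rho))$. This is Widman's hole-filling inequality [24]. It implies that $\mathcal E$ either vanishes or grows at least like a positive power of $\rho$. The logarithmic bound excludes such growth. So $\xi$ is constant, a contradiction. ∎

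### 4.4 Error estimates

**Theorem 1 (Error estimate on regular meshes).** *Fix $\sigma,\Lambda,\gamma>0$. There are $h_0>0$, a constant $C$ independent of $\gamma$, and an absolute constant $p$ such that the following holds. Let $h\le h_0$ and $\tau\le\Lambda h^2$. Suppose that $S^0$ lies over $\Gamma(0)$ and that $E\le|\log h|^\gamma$. If $S^0,\dots,S^{\bar n}$ are $\sigma$-regular and $t_{\bar n}\le T$, then each $S^n$ lies over $\Gamma_n$, and*

$$
\|z^n\|_\infty+\|U_h^n-u(t_n)\|_\infty\le CE^ph^2|\log h|, \tag{4.12}
$$

$$
\|\nu_h^n-\nu\|_\infty+\|\nabla(U_h^n-u(t_n))\|_\infty\le CE^ph. \tag{4.13}
$$

*Moreover, $N_n\le CE^p$ for all $n\le\bar n$, and $N_n\le C$ when $t_n\ge\sqrt h$.*

*Proof.* We first assume (H).

*Step 1: gradients.* Let $\theta>0$, and take $R\ge1$ from Lemma 5, applied with $2\sigma$ and the diffusion constants $1,D_1,\dots,D_r$. Fix a vertex $x_0^n$. Project the part of $S^n$ within distance $O(Rh)$ of it onto the tangent plane of $\Gamma_n$ at $\mathbf a(x_0^n,t_n)$. This gives a planar $2\sigma$-regular triangulation.

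For $t_n-Rh^2\le t_m\le t_n$, its edge lengths agree with those of $S^m$ up to a relative error $O(R^2h^{2-2\eta})$, by (3.1) and Lemma 1. Thus (3.6) remains true with the matrices of this fixed planar mesh. During this time the projected vertices move by $o(h)$.

If negative times occur, extend $\varepsilon$ and $e$ by their initial values. At those times (3.6) holds with right-hand side $O(Eh^2)$.

Rescale lengths by $h$ and times by $h^2$, and set

$$
\xi=\frac{\varepsilon-\varepsilon_0^n}{\Omega h^2},\qquad \Omega=C\big(\kappa_n^*+R(1+E_n)\big).
$$

By Lemma 2 and (4.8), the hypotheses of Lemma 5 hold with a constant $C$ independent of $\theta$. Since the vertex is arbitrary, $\kappa_n\le1+C\theta\Omega$.

The same argument applies to each component of $e$, with $\Omega=C(\lambda_n^*+R((\kappa_n^*)^p+E_n))$. Fixing $\theta$ small, we obtain

$$
\kappa_n\le\tfrac12\kappa_n^*+C(1+E_n),\qquad \lambda_n\le\tfrac12\lambda_n^*+C\big((\kappa_n^*)^p+E_n\big). \tag{4.14}
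$$

Taking maxima over $n\le\bar n$ gives $\kappa_n\lesssim E$ and $\lambda_n\lesssim E^p$.

Now let $k(t)=\max\{\kappa_n:t\le t_n\le t_{\bar n}\}$. For $t\ge h$, (4.14) gives $k(t)\le\frac12k(t-h)+C$. Hence $\kappa_n\lesssim1+2^{-t_n/h}E$, and so $\kappa_n^*\lesssim1$ for $t_n\ge\sqrt h/2$.The same iteration for $\lambda$, started at $\sqrt h/2$, gives $N_n\lesssim1$ for $t_n\ge\sqrt h$. Estimate (4.13) follows from (3.1).

*Step 2: values.* Since $E\le|\log h|^\gamma$, Step 1 gives $\tau\sum_mN_m^{8p}\lesssim1$. It also gives $a_m'\lesssim E^ph^2$. Apply Hölder's inequality with exponents $8,8,4/3$ to the sum in (4.7). This yields

$$
Z_n^8\lesssim(E^ph^2|\log h|)^8+\tau\sum_{m<n}Z_m^8 .
$$

The discrete Grönwall lemma proves (4.12).

*Step 3: removal of (H).* Hypothesis (H) holds at $n=0$. Suppose it holds up to some $n<\bar n$. By Lemma 1, $S^{n+1}$ lies over $\Gamma_{n+1}$. By Lemma 2 and Steps 1 and 2,

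$$
Z_{n+1}\le Z_n+Ch^2N_n^2\le CE^{2p}h^2|\log h|\le h^{2-\eta}.
$$

Induction completes the proof. ∎

The constants do not depend on $\tau$. Letting $\tau\to0$ with $h$ fixed shows that the same estimates hold for the semi-discrete scheme.

### 4.5 Lifetime of the mesh and convergence on the whole interval

**Theorem 2 (Convergence without remeshing).** *There is $T_0\in(0,T]$, depending only on $\sigma$, $\Lambda$, the data and the exact solution, with the following property. Let $S^0$ be $\sigma$-regular and lie over $\Gamma(0)$, and let $E\le|\log h|^\gamma$. For sufficiently small $h$ and $\tau\le\Lambda h^2$, the scheme is well defined and $S^n$ is $2\sigma$-regular for $t_n\le T_0$. In particular, (4.12) and (4.13) hold on $[0,T_0]$.*

*Proof.* There is $c(\sigma)>0$ such that a $\sigma$-regular triangle remains $2\sigma$-regular if the logarithms of its edge lengths change by at most $c(\sigma)$.

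Suppose that $S^0,\dots,S^n$ are $2\sigma$-regular. By Lemma 1 and Theorem 1, the logarithm of each edge length changes up to time $t_{n+1}$ by at most

$$
C\tau\sum_{m\le n}\kappa_m^2\le C\big(t_{n+1}+\sqrt h\,E^{2p}\big).
$$

Choose $T_0$ with $CT_0\le c(\sigma)/2$, take $h$ small, and argue by induction. Since $C$ does not depend on $\gamma$, neither does $T_0$. ∎

A *remeshing* at time $t_n$ replaces $S^n$ by any $\sigma$-regular mesh that lies over $\Gamma_n$ and has its vertices on $S^n$. The new concentrations are obtained by interpolating $U_h^n$.

For large enough $\sigma$ such meshes exist. Indeed, by (4.13), moving the vertices of a regular triangulation of $\Gamma_n$ along the normals to $S^n$ hardly changes its edge lengths. The next theorem does not depend on how the new mesh is found.

**Theorem 3 (Convergence on the whole interval).** *Start from interpolated data on a $\sigma$-regular mesh lying over $\Gamma(0)$, and let $\tau\le\Lambda h^2$. Remesh whenever the mesh ceases to be $2\sigma$-regular. For sufficiently small $h$, the number of remeshings in $[0,T]$ is bounded independently of $h$ and $\tau$. There are $C$ and $\gamma$, also independent of $h$ and $\tau$, such that for all $t_n\le T$,*

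$$
\|z^n\|_\infty+\|w^n\|_\infty+h\|\nu_h^n-\nu\|_\infty+h\|\nabla w^n\|_\infty\le Ch^2|\log h|^\gamma .
$$

*Proof.* The constants in Theorems 1 and 2 are uniform with respect to the starting time. By Lemma 1, the first mesh that fails to be $2\sigma$-regular is still $3\sigma$-regular, so Theorem 1 applies to it.

The nodal errors after remeshing are values of the old functions $z^n$ and $w^n$. Thus the initial errors $E^{(j)}$ of successive runs satisfy

$$
E^{(0)}=1,\qquad E^{(j+1)}\le C\big(E^{(j)}\big)^p|\log h| .
$$

Each of them is bounded by a power of $|\log h|$. Theorem 2 therefore applies to each run, with the same $T_0$. There are at most $1+T/T_0$ runs, and Theorem 1 gives the estimate on each. ∎

## 5 An example of mesh collapse

The arguments above apply unchanged to closed surfaces in $\mathbb R^2\times(\mathbb R/2\pi\mathbb Z)$. In this space, the cylinder of radius $\sqrt{1-2t}$ moves by mean curvature and is smooth for $t<1/2$.

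**Proposition 1 (Collapse before the singular time).** *There are $\sigma$ and $\sigma$-regular meshes inscribed in the unit cylinder, with $h\to0$, for which the lumped semi-discrete scheme $M\dot x=-Ax$ produces degenerate triangles before $t=1/4$.*

*Proof.* Let $h=\pi/J$ with $J$ a large integer. Stack horizontal regular $J$-gons of radius $\rho$, joined alternately by two kinds of layers.

- A *prism* of height $\xi h$ joins two aligned polygons. Its rectangles are all split along diagonals of the same direction.
- An *antiprism* of height $(1-\xi)h$ joins two polygons that differ by a rotation through the angle $h$.

After $2J$ pairs of layers the mesh closes up. Start from $\rho=1$ and $\xi=1/10$. These meshes are $\sigma$-regular with $\sigma$ independent of $J$. The area of one pair of layers is

$$
\mathcal A=2J\rho\sin h\,\Big(\xi h+\sqrt{(1-\xi)^2h^2+\rho^2(1-\cos h)^2}\Big).
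$$

The vector $Ax$ is the gradient of the area. It does not depend on how a planar rectangle is split, so it has all the symmetries of the untriangulated polyhedron. These act transitively on the vertices and include, for each vertex, the reflection in the plane through that vertex and the axis. All lumped masses equal $\mathcal A/(2J)$.

The family parametrized by $(\rho,\xi)$ is therefore invariant under the scheme. On each pair of layers the mass matrix induces the metric $\mathcal A(\dot\rho^2+h^2\dot\xi^2/4)$. Hence, for $0<\xi\le1/10$ and $1/2\le\rho\le1$,

$$
\dot\rho=-\frac{\partial_\rho\mathcal A}{\mathcal A}=-\frac1\rho+O(h^2),\qquad \dot\xi=-\frac{4\,\partial_\xi\mathcal A}{h^2\mathcal A}=-\frac{\rho^2}{2(1-\xi)^2}+O(h^2).
$$

As long as $\xi>0$ and $t\le1/4$, integration gives $\rho^2=1-2t+O(h^2)$ and

$$
(1-\xi)^3=0.729+\tfrac32(t-t^2)+O(h^2).
$$

At $t=1/4$ the right-hand side would exceed $1$. So $\xi$ reaches zero earlier, and the prisms collapse. ∎

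For fixed $h$, the fully discrete solution converges to the semi-discrete one as $\tau\to0$, up to any time before the collapse. Thus Theorem 2 cannot hold in general with $T_0=T$, even if $2\sigma$ is replaced by a larger constant.

## 6 Conclusions

Dziuk's algorithm with linear elements converges for closed surfaces, with or without mass lumping, and so does its coupling to the reaction-diffusion scheme of [15]. Theorem 1 gives the orders of linear interpolation in the maximum norm, apart from one logarithm in the values. Its mesh hypothesis can be checked during a computation, and by Theorem 2 it holds automatically for a time independent of $h$. Theorem 3 justifies occasional remeshing, and Proposition 1 shows that this can be necessary.

The estimates also bear on invariant regions. If the exact concentrations stay in some region, then by (4.12) the discrete ones stay within $O(h^2|\log h|)$ of it for interpolated data, even when the moving mesh loses the Delaunay property.

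We have assumed quasi-uniform meshes and $\tau=O(h^2)$, the scaling that balances the errors in time and space. Graded meshes and larger time steps are not covered. The collapse has been proved only for the lumped scheme on a periodic cylinder.
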